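\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\w}{\omega}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\!\restriction\!}
\newcommand{\cat}{{}^\frown}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\AP}{\mathbb A}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sy}{\mathcal S}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bG}{\mathbf G}
\newcommand{\cc}{\mathfrak c}
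\newcommand{\bb}{\mathfrak b}
\newcommand{\spl}{\mathfrak s}
\newcommand{\zz}{\mathfrak z}
\newcommand{\sr}{\mathfrak s(\R)}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}

\begin{document}

\title{There may be no Efimov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is consistent, relative to $\ZFC$, that every infinite compact Hausdorff space contains a non-trivial convergent sequence or a copy of $\beta\N$. Efimov's problem is therefore independent of $\ZFC$. We also show, relative to large cardinals, that the cofinality hypothesis cannot be removed from the theorem of Brian and Dow on small Efimov spaces.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{Efimov space} is an infinite compact Hausdorff space with no non-trivial convergent sequence and no subspace homeomorphic to $\beta\N$. This paper settles the following question, which dates from 1969.

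\medskip
\noindent\textbf{Efimov's problem \cite{efimov,hart}:} Is there an Efimov space?
\medskip

The first consistent examples are due to Fedor\v{c}uk (see \cite{hart}). To describe the later ones, let $\zz$ be the least weight of an infinite compact Hausdorff space without non-trivial convergent sequences. Let $\sr$ be the least number of open subsets of $\R$ needed to split all infinite sets of reals.

\begin{theorem*}[Brian and Dow \cite{BD}]
If $\sr\le\kappa=\mathrm{cof}([\kappa]^{\aleph_0},\sub)$, then $\zz\le\kappa$.
\end{theorem*}

\noindent When $\kappa<\cc$ this gives an Efimov space. Two further results give Efimov spaces with no control of the weight.
\begin{itemize}
\item[$\circ$] Dow's construction \cite{Dow} works whenever $\spl\le\kappa=\mathrm{cof}([\kappa]^{\aleph_0},\sub)<\cc$ for some $\kappa$; see \cite[Section 6]{BD}.
\item[$\circ$] Dow and Shelah \cite{DS} constructed an example from $\bb=\cc$.
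\end{itemize}
Whether the extra hypotheses can be dropped altogether has remained open; see \cite{Dow2,KK} for recent accounts. Brian and Dow end their paper by asking whether there can fail to be an Efimov space, and also whether the inequality $\zz\le\sr$ can fail. We answer both questions.

\begin{theorem}\label{thm:main}
Every model of $\ZFC+\CH$ has a cardinal-preserving forcing extension in which $\bb=\aleph_1$, $\spl=\cc=\aleph_2$, and every infinite compact Hausdorff space contains a non-trivial convergent sequence or a copy of $\beta\N$.
\end{theorem}

\noindent Hence the existence of an Efimov space is independent of $\ZFC$. By the results just quoted, these are the only possible values of $\bb$, $\spl$ and $\cc$ in a model with $\cc\le\aleph_2$ and no Efimov space.

\begin{theorem}\label{thm:z}
Suppose $\aleph_\w$ is a strong limit and $2^{\aleph_\w}=\aleph_{\w+2}$. Then some ccc extension satisfies $\sr=\aleph_{\w+1}<\zz$.
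\end{theorem}

\noindent The hypothesis here is consistent relative to large cardinals \cite{Magidor}. Theorem~\ref{thm:main} uses no large cardinals.

Several ingredients come from earlier work. Largeness notions on finite sets were used to force $\bb<\spl$ by Shelah \cite{Shelah}. Extending an ultrafilter while keeping both Mathias genericity and an unbounded real is an idea of Blass and Shelah \cite{BS}. Building an iteration generically out of countable models follows Goldstern, Kellner, Shelah and Wohofsky \cite{GKSW}. Our Ramsey theorem is proved by a ranked form of the accept--reject method \cite{GP}, and it has a game as one alternative, as in Gowers \cite{Gowers}.

Section~\ref{sec:criterion} contains the topology: it isolates three properties of an iteration that exclude Efimov spaces. Section~\ref{sec:ramsey} proves the Ramsey theorem, and Section~\ref{sec:model} uses it to obtain these properties. Theorem~\ref{thm:z} is proved, independently, in Section~\ref{sec:z}. Section~\ref{sec:questions} lists some questions.

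\section{A criterion for having no Efimov spaces}\label{sec:criterion}

Let $V_0\models\CH$, and let $V_\alpha$, $\alpha\le\w_2$, be the models given by a finite support iteration of $\sigma$-centered posets of size at most $\aleph_1$. The following facts are standard. $\CH$ holds in $V_\alpha$ for $\alpha<\w_2$. If $\mathrm{cf}(\beta)>\w$, every real of $V_\beta$ lies in an earlier model. Finally, $V_{\w_2}$ is an extension of each $V_\beta$ by a poset with \emph{precaliber $\aleph_1$}: every $\w_1$-sequence of conditions has an uncountable centered subsequence.

Given disjoint infinite sets $D_n\sub\w$, $n\in\w$, call $S$ \emph{wide} if $S\cap D_n$ is infinite for infinitely many $n$.

\begin{theorem}\label{thm:criterion}
Suppose that in $V_{\w_2}$ there are a free ultrafilter $\V$ on $\w$ and sets $W_\alpha\in\V\cap V_{\alpha+1}$, $\alpha<\w_2$, such that:
\begin{itemize}
\item[(H1)] $W_\alpha\sub^*F$ for every $F\in\V\cap V_\alpha$.
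\item[(H2)] $\w^\w\cap V_0$ is unbounded.
\item[(H3)] Whenever $X_\alpha\sub W_\alpha$, $\alpha<\w_2$, are infinite, there are stationarily many $\beta<\w_2$ with the following property. There are disjoint infinite sets $D_n$, each almost contained in every $W_\alpha$ with $\alpha<\beta$, such that every wide set has infinite intersection with some $X_\alpha$ with $\alpha<\beta$.
\end{itemize}
Then there is no Efimov space in $V_{\w_2}$.
\end{theorem}

For the rest of the section we work in $V_{\w_2}$ and assume, for a contradiction, that $K$ is an Efimov space. For $e:\w\to K$ and an ultrafilter $u$ on $\w$, write $e(u)$ for the $u$-limit of $e$. A pair $(A^0,A^1)$ of subsets of $\w$ is \emph{$e$-separated} if $e[A^0]$ and $e[A^1]$ have disjoint closures. A family of pairs is \emph{independent} if, whenever one side is chosen from each of finitely many pairs, the chosen sets have a common point.

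A sequence in $K$ that is not eventually constant does not converge. So there are two open sets with disjoint closures, each containing infinitely many of its terms.

\begin{lemma}\label{lem:indep}
For no $e:\w\to K$ is there an independent family of $\aleph_2$ many $e$-separated pairs.
\end{lemma}
\begin{proof}
As $\cc\le\aleph_2$, we could take independent pairs $(A^0_Y,A^1_Y)$ indexed by the sets $Y\sub\w$. By compactness choose $z_n\in\bigcap_{Y\ni n}\overline{e[A^0_Y]}\cap\bigcap_{Y\not\ni n}\overline{e[A^1_Y]}$. For every $Y$, the sets $\{z_n:n\in Y\}$ and $\{z_n:n\notin Y\}$ have disjoint closures. So the closure of $\{z_n:n\in\w\}$ is a copy of $\beta\N$.
\end{proof}

The next lemma is a version of the familiar fact that Knaster posets do not fill gaps.

\begin{lemma}\label{lem:tail}
Let $\beta<\w_2$ have cofinality $\w_1$, and let $v$ be an ultrafilter on $\w$. There is an ultrafilter $u$ such that for every $U\in u$ there is $\gamma<\beta$ for which
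\begin{equation}\tag{$*$}
U\text{ meets every }X\in V_\beta\text{ that meets all members of }v\cap V_\gamma.
\end{equation}
\end{lemma}
\begin{proof}
It suffices to show that $\w$ is not covered by finitely many sets $U_1,\dots,U_k$ that fail $(*)$ for all $\gamma<\beta$. Work in $V_\beta$, and suppose a condition $r$ of the remaining forcing forces that $\dot U_1,\dots,\dot U_k$ is such a cover.

Let $\langle\gamma_\xi:\xi<\w_1\rangle$ increase to $\beta$. Choose $r_\xi\le r$ and sets $X^1_\xi,\dots,X^k_\xi$ such that $r_\xi$ forces each $X^l_\xi$ to miss $\dot U_l$ and to meet all members of $\dot v\cap V_{\gamma_\xi}$. Take an uncountable $I$ with $\{r_\xi:\xi\in I\}$ centered, and let $T_l=\bigcup_{\xi\in I}X^l_\xi$. Then $\bigcap_lT_l=\emptyset$, since some condition would force a point of this intersection to lie outside every $\dot U_l$.

Choose $\xi\in I$ with $T_1,\dots,T_k\in V_{\gamma_\xi}$. Then $r_\xi$ forces that each $T_l$ meets all members of $\dot v\cap V_{\gamma_\xi}$, and therefore belongs to $\dot v$. This is absurd.
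\end{proof}

Condition $(*)$ persists when $\gamma$ increases, so one $\gamma$ serves for any countably many members of $u$.

\begin{lemma}\label{lem:small}
Given $e_n:\w\to K$, $n\in\w$, there are an ultrafilter $u$ and $\beta<\w_2$ with the following property. If $O_n$ is an open neighborhood of $e_n(u)$ for each $n$, then some infinite $Y\in V_\beta$ satisfies $Y\sub^*e_n^{-1}[O_n]$ for all $n$.
\end{lemma}
\begin{proof}
We claim that there is $\beta$ of cofinality $\w_1$ such that, for every $n$ and every $e_n$-separated pair, each infinite $X\in V_\beta$ has an infinite subset in $V_\beta$ missing one side of the pair.

If not, choose a counterexample for each $\beta$ of cofinality $\w_1$. By pressing down and $\CH$ in the intermediate models, the same $n$ and $X$ occur for all $\beta$ in an unbounded set $T$. Thin out $T$ so that the pair chosen at $\beta$ lies in $V_{\beta'}$ whenever $\beta<\beta'$ are in $T$. Both sides of the pair at $\beta$ have infinite intersection with each infinite subset of $X$ in $V_\beta$. By induction the pairs are independent, contrary to Lemma~\ref{lem:indep}.

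Fix $\beta$ as claimed, and apply Lemma~\ref{lem:tail} with $v=\V$ to get $u$. Given the $O_n$, take closed neighborhoods $C_n\sub O_n$ of $e_n(u)$. There is $\gamma<\beta$ such that every $e_n^{-1}[C_n]$ meets all infinite $X\sub^*W_\gamma$ in $V_\beta$. The pair $(e_n^{-1}[C_n],e_n^{-1}[K\setminus O_n])$ is $e_n$-separated. So the sets almost contained in $e_n^{-1}[O_n]$ are dense open below $W_\gamma$ in $([\w]^\w\cap V_\beta,\sub^*)$. This poset is $\sigma$-closed in $V_\beta$, and therefore remains $\w$-distributive after ccc forcing, by Easton's lemma \cite[Lemma 15.19]{Jech}. Thus these dense open sets have a common member $Y$.
\end{proof}

We now find infinitely many points of $K$ that can be doubled simultaneously over every intermediate model.

\begin{lemma}\label{lem:double}
Let $e:\w\to K$ be injective. There are ultrafilters $q_i$, $i\in\w$, such that the points $e(q_i)$ are distinct and, for every $\delta<\w_2$, there is an $e$-separated pair both of whose sides meet every member of $\bigcup_i q_i\cap V_\delta$.
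\end{lemma}
\begin{proof}
As $e[W_\alpha]$ does not converge to $e(\V)$, there are an infinite $X_\alpha\sub W_\alpha$ and $F_\alpha\in\V$ such that $(X_\alpha,F_\alpha)$ is $e$-separated. By (H1) and (H3) we can find $\beta$ and $D_n$ as in (H3) with $D_n\sub^*F_\alpha$ for all $n$ and all $\alpha<\beta$.

Each $e[D_n]$ has infinitely many accumulation points, so we can pick one for each $n$, all distinct. Infinitely many of these have pairwise disjoint closed neighborhoods. After discarding some $D_n$, shrinking the others and renumbering, we may assume that the sets $e[D_n]$ have disjoint closures. This preserves the conclusion of (H3). Let $d_n$ enumerate $D_n$. Apply Lemma~\ref{lem:small} to $e_n=e\circ d_n$, obtaining $u$ and an ordinal $\beta_0$. The points $e_n(u)$ are distinct.

Let $\delta<\w_2$. Choose open sets $O^0_\delta,O^1_\delta$ with disjoint closures such that both sets $B^l_\delta=\{n\in W_\delta:e_n(u)\in O^l_\delta\}$ are infinite. There are an infinite $Y\in V_{\beta_0}$ and $h\in\w^\w$ with $e_n[Y\setminus h(n)]\sub O^l_\delta$ for all $n\in B^l_\delta$. By (H2), some $f\in V_0$ exceeds $h$ infinitely often on each of $B^0_\delta$ and $B^1_\delta$. The same $Y$ and $f$ work for all $\delta$ in an unbounded set $T$. Put $D'_n=d_n[Y\setminus f(n)]$. For $\delta\in T$ and $l<2$, we have $e[D'_n]\sub O^l_\delta$ for infinitely many $n\in W_\delta$.

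Consider $c\in\prod_nD'_n$ and $\delta\in T$ with $c\in V_\delta$. If $Z$ belongs to $V_\delta$ and to the image ultrafilter $c(\V)$, then $c(n)\in Z$ for almost all $n\in W_\delta$, by (H1). So $Z$ meets both $e^{-1}[O^0_\delta]$ and $e^{-1}[O^1_\delta]$. It therefore suffices to find $c_i\in\prod_nD'_n$ such that the points $e(c_i(\V))$ are distinct.

We claim that for each $g\in\w^\w$ there are $c\in\prod_n(D'_n\setminus g(n))$ and $\alpha<\beta$ with $X_\alpha\in c(\V)$. Otherwise all the sets $\{n:X_\alpha\cap D'_n\sub g(n)\}$, $\alpha<\beta$, belong to $\V$, and some $W_\delta$ is almost contained in all of them. Each $X_\alpha\cap D_n$ is finite. Hence the wide set $\bigcup_{n\in W_\delta}(D'_n\setminus g(n))$ is almost disjoint from every $X_\alpha$, $\alpha<\beta$, a contradiction.

Using the claim, choose $c_i$ and $\alpha_i<\beta$ recursively so that $X_{\alpha_i}\in c_i(\V)$ and the range of $c_i$ lies in $\bigcap_{j<i}F_{\alpha_j}$. For $j<i$, the pair $(X_{\alpha_j},F_{\alpha_j})$ shows that $e(c_j(\V))\ne e(c_i(\V))$.
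\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Start with an injection $e_0:\w\to K$. Given $e_n$, let $q^n_i$, $i\in\w$, be as in Lemma~\ref{lem:double}, and put $e_{n+1}(i)=e_n(q^n_i)$. Define Boolean endomorphisms of $\mathcal P(\w)$ by
\[
\phi_n(X)=\{i:X\in q^n_i\},\qquad \Phi_n=\phi_{n-1}\circ\dots\circ\phi_0,
\]
with $\Phi_0$ the identity. By induction, $e_n^{-1}[O]\sub\Phi_n(e_0^{-1}[O])$ for every open $O\sub K$. By compactness there are ultrafilters $v_n$ with $v_n=\phi_n^{-1}[v_{n+1}]$ for all $n$. Call $X\sub\w$ \emph{$\gamma$-positive} if, for every $m$, the set $\Phi_m(X)$ meets all members of $v_m\cap V_\gamma$.

The set $\Sigma$ of $\gamma<\w_2$ such that $\mathcal P(\w)\cap V_\gamma$ is closed under all $\phi_n$ is unbounded. Let $\beta$ be a limit point of $\Sigma$ of cofinality $\w_1$, so that $\beta\in\Sigma$.

\smallskip
\noindent\emph{Claim. There are $\gamma<\beta$ and an $e_0$-separated pair $(A^0,A^1)$ such that, whenever $X\in V_\beta$ is $\gamma$-positive, so are $X\cap A^0$ and $X\cap A^1$.}
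\smallskip

For each $n$, take an $e_n$-separated pair $(C^0_n,C^1_n)$ from Lemma~\ref{lem:double} with $\delta=\beta$. For $l<2$, extend $(q^n_i\cap V_\beta)\cup\{C^l_n\}$ to an ultrafilter $q^{n,l}_i$. Let $u_n$ be given by Lemma~\ref{lem:tail} for $v_{n+1}$, and let $y_{n,l}$ be the $u_n$-limit of $\langle e_n(q^{n,l}_i):i\in\w\rangle$.

Since $y_{n,0}\ne y_{n,1}$, the sequence $y_{0,0},y_{0,1},y_{1,0},y_{1,1},\dots$ is not eventually constant. Take open sets $O^0,O^1$ with disjoint closures, each containing infinitely many of its terms, and put $A^k=e_0^{-1}[O^k]$. When $y_{n,l}\in O^k$, the set
\[
U_{n,l,k}=\{i:e_n(q^{n,l}_i)\in O^k\}
\]
belongs to $u_n$. Choose $\gamma\in\Sigma\cap\beta$ so that each such set satisfies $(*)$ for $v_{n+1}$.

Let $X\in V_\beta$ be $\gamma$-positive, let $k<2$, and let $Y\in v_m\cap V_\gamma$. Pick $n\ge m$ and $l$ with $y_{n,l}\in O^k$. Put $\psi=\phi_{n-1}\circ\dots\circ\phi_m$ and $Z=\Phi_n(X)\cap\psi(Y)$. Both $Z$ and $\phi_n(Z)$ lie in $V_\beta$. Moreover $\phi_n(Z)$ meets all members of $v_{n+1}\cap V_\gamma$, because $\phi_n(\psi(Y))$ is one of them. So there is $i\in\phi_n(Z)\cap U_{n,l,k}$. Then $Z$ and $e_n^{-1}[O^k]$ both belong to $q^{n,l}_i$. Therefore
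\[
\emptyset\ne Z\cap\Phi_n(A^k)=\psi\big(\Phi_m(X\cap A^k)\cap Y\big).
\]
Thus $\Phi_m(X\cap A^k)$ meets $Y$, and the claim is proved.

By pressing down, one $\gamma$ works for unboundedly many $\beta$. Thin these out so that the pair chosen at $\beta$ lies in $V_{\beta'}$ for all later $\beta'$. As $\w$ is $\gamma$-positive, the claim shows by induction that these pairs are independent. This contradicts Lemma~\ref{lem:indep}.
\end{proof}

\section{A Ramsey theorem for large sets}\label{sec:ramsey}

To obtain (H3), we will move points of the sets $D_n$ to nearby points of $X_\alpha$, without losing genericity over a countable model. The game below lets an opponent decide where the points go.

Let $\Lambda$ be a partition of $\w$ into intervals, called \emph{blocks}. In this section only, an infinite block is allowed. Write $\Lambda[F]$ for the union of the blocks meeting $F$. There are two distinct kinds of \emph{moves}: a \emph{point move} is a natural number, and a \emph{set move} is a nonempty finite set of natural numbers. A \emph{position} is a finite sequence of moves, each lying in one block, with the blocks strictly increasing.

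Let $\X$ be a set of finite sequences of moves. A set $F$ is \emph{$\X$-free} if no position using only numbers from $F$ belongs to $\X$. For finite $u\sub W\sub\w$, consider the following game, which starts at the empty position. In each round Player I selects a block $J$ that meets $u$ and lies beyond the blocks already used. He then either appends a set move included in $u\cap J$, or asks Player II to append a point move from $W\cap J$. Write
\[
u\to_W\X
\]
if I has a strategy to reach a position in $\X$. This relation is preserved by enlarging $u$ and by shrinking $W$, as long as $u\sub W$. It depends on $W$ only through $W\cap\Lambda[u]$. For a family $B$ of finite sets, $W$ is \emph{$B$-winning} if $u\to_W\X$ for every $u\in B$ with $u\sub W$. Subsets of $B$-winning sets are $B$-winning.

\begin{definition}
Let $\Sy$ be a nonempty countable set of pairs $(B,B')$ of families of nonempty finite subsets of $\w$. Assume that every member of $B'$ includes a member of $B$, and that every second coordinate is also a first coordinate. Call the coordinates \emph{shapes}, and call $F\sub\w$ \emph{large}, or $\Sy$-large, if it includes infinitely many members of each shape. We say $\Sy$ is a \emph{system} if:
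\begin{itemize}
\item[(S1)] Each shape is infinite, and each integer lies in only finitely many of its members.
\item[(S2)] For any two shapes there is a shape each of whose members includes a member of both.
\item[(S3)] For all $(B,B')\in\Sy$, all shapes $C$, and all $\Lambda$ and $\X$, every large set includes an $\X$-free member of $B$ or a $B'$-winning member of $C$.
\end{itemize}
A family of nonempty finite sets is \emph{unavoidable} if every large set includes one of its members.
\end{definition}

The single pair $([\w]^1,[\w]^1)$ forms a system. The union of an increasing sequence of systems is a system. Being a system and being unavoidable are $\Pi^1_1$ properties, so they are absolute.

Fix a system $\Sy$. By (S2) we can fix shapes $C_0,C_1,\dots$ such that each member of $C_{n+1}$ includes a member of $C_n$ and, for each shape $C$ and all large $n$, each member of $C_n$ includes a member of $C$. Call $t$ \emph{$k$-remote} if $\min t\ge k$ and $t\in C_n$ for some $n\ge k$. A set is large exactly when it has a $k$-remote subset for every $k$. Consequently, a countable family whose finite intersections are large has a large pseudo-intersection.

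A pair $(B,B')$ of unavoidable families is \emph{good} if every member of $B'$ includes a member of $B$ and, for all $\Lambda$ and $\X$, every large set includes an $\X$-free member of $B$ or a large $B'$-winning set.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $F_0\cup F_1$ is large, then $F_0$ or $F_1$ is large.
\item To verify goodness, it suffices to consider partitions with finite blocks.
\item Every pair in $\Sy$ is good.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $F_0$ is not large. After deleting finitely many points, there is $(B,B')\in\Sy$ such that $F_0$ includes no member of $B$. Let $\Lambda=\{\w\}$, and let $\X$ consist of the one-term positions given by point moves from $F_1$. By (S3), $F_0\cup F_1$ includes a $B'$-winning $k$-remote set $w$ for each $k$. For large $k$ this $w$ includes a member of $B'$, and so $w\sub F_1$.

(2) Suppose $\Lambda$ has an infinite block. By (1), any large set has a large subset $W$ inside that block such that all or none of the point moves from $W$ give one-term positions in $\X$. Then $u\to_W\X$ for every nonempty finite $u\sub W$ that is not $\X$-free. So $W$ includes a free member of $B$ or is $B'$-winning.

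(3) Suppose the blocks are finite and the large set $F$ includes no free member of $B$. Use (S3) and (S1) to choose $B'$-winning $j$-remote sets $w_j\sub F$, so far apart that no block and no member of $B'$ meets two of them. Their union is large and $B'$-winning.
\end{proof}

Let $\LL$ be a family of finite sets closed under subsets. A \emph{rank} on $\LL$ is an ordinal-valued function $r$ such that for every $s\in\LL$ there is $k(s)$ with
\[
r(s\cup t)<r(s)\quad\text{whenever $t$ is $k(s)$-remote and $s\cup t\in\LL$.}
\]
If no large set has all its finite subsets in $\LL$, then $\LL$ has a rank with countable ordinal values. Indeed, taking $k(s)$ above all elements of $s$ makes the relation between $s\cup t$ and $s$ well-founded.

\begin{lemma}\label{lem:rank}
For $0<\rho<\w_1$ there is an unavoidable family $B_\rho$ with the following property, which persists in forcing extensions. If $\LL$ has a rank with values below $\rho$, then every large set has a large subset that includes no member of $B_\rho\cap\LL$.
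\end{lemma}
\begin{proof}
Fix a surjection $\varepsilon:\w\to\rho$. By (S1), choose $b(m)\ge m$ bounding all members of $C_0,\dots,C_m$ whose minimum is at most $m$. A \emph{chain} is a sequence $m_0,t_0,m_1,t_1,\dots$ in which $m_i\in\w$, the set $t_i$ is $m_i$-remote, and $m_{i+1}>b(\max t_i)$. Along a chain put $\rho_{-1}=\rho$ and
\[
\rho_i=\max\{\varepsilon(j):j\le m_i\text{ and }\varepsilon(j)<\rho_{i-1}\}
\]
for as long as this set is nonempty. Let $B_\rho$ consist of the sets $\{m_0,\dots,m_i\}\cup t_0\cup\dots\cup t_{i-1}$ coming from chains for which $\rho_i$ is undefined. Every large set carries an infinite chain, so $B_\rho$ is unavoidable.

Let $r$ be the given rank. In the given large set choose sets $a_j\in C_j$ in increasing order, with $\min a_j\ge j$. Require that $\min a_j$ exceed $k(s)$ and $\min\varepsilon^{-1}(r(s))$ for every $s\in\LL$ included in $\bigcup_{i<j}a_i$. Then $W=\bigcup_ja_j$ is large.

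Consider a finite chain in $W$ whose underlying set lies in $\LL$, and let $s_i=t_0\cup\dots\cup t_{i-1}$. By the choice of $b$, the piece $a_j$ containing $m_i$ comes after all pieces meeting $s_i$. Hence $m_i$ exceeds $k(s_i)$ and $\min\varepsilon^{-1}(r(s_i))$. So if $r(s_i)<\rho_{i-1}$, then $\rho_i$ is defined and $\rho_i\ge r(s_i)$, while $r(s_i)>r(s_{i+1})$ if the chain continues. By induction all the $\rho_i$ are defined.
\end{proof}

\begin{theorem}\label{thm:ramsey}
Let $\Lambda$ have finite blocks and let $F$ be large. If the family of finite $\X$-free subsets of $F$ has a rank $r$ with values below $\rho$, then $F$ has a large $B_\rho$-winning subset.
\end{theorem}
\begin{proof}
We may assume that the empty position is not in $\X$. First observe that for any $\Y$, every large set has a large subset $W$ satisfying one of the following:
\begin{itemize}
\item[(i)] for each $n$, almost all members of $C_n$ included in $W$ are $\Y$-free;
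\item[(ii)] for some $k$, every $k$-remote $t\sub W$ satisfies $t\to_W\Y$.
\end{itemize}
Indeed, suppose the set includes $\Y$-free members of every $C_j$ arbitrarily far out. Choose such $a_j\in C_j$ so that no member of $C_0,\dots,C_j$ meets both $a_j$ and an earlier $a_i$. Their union satisfies (i). In the other case Lemma~\ref{lem:basic}(3) gives (ii). Both alternatives pass to large sets almost contained in $W$.

Define increasing sets $\X_\nu$, $\nu\le\rho$, with $\X_0=\X$ and unions at limits, while shrinking $F$ modulo finite sets. At step $\nu$, arrange (i) or (ii) for each of the countably many families
\[
\Y_{\nu,\sigma}=\{\tau:\sigma\cat\tau\in\X_\nu\},\qquad\sigma\text{ a position}.
\]
Form $\X_{\nu+1}$ by adding to $\X_\nu$ those $\sigma$ for which (ii) was arranged. There are countably many steps, so taking pseudo-intersections leaves one large $W\sub F$ satisfying all the chosen alternatives.

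We show by induction on $\nu=r(s)$ that no finite $\X$-free $s\sub W$ is $\X_{\nu+1}$-free. Otherwise (i) holds for $\Y_{\nu,\sigma}$ for each of the finitely many positions $\sigma$ in $s$. Choose a $k(s)$-remote $t\sub W$, beyond $\Lambda[s]$, that is free for all these families. Then $s\cup t$ is $\X_\nu$-free, and in particular $\X$-free. As $r(s\cup t)+1\le\nu$, this contradicts the induction hypothesis. Taking $s=\emptyset$, we see that the empty position belongs to $\X_{r(\emptyset)+1}$.

Let $\LL$ consist of the finite $u\sub W$ for which $u\to_W\X$ fails. For $u\in\LL$, let $r'(u)$ be the least $\nu$ with $u\to_W\X_{\nu+1}$. Then $r'(u)\le r(\emptyset)<\rho$. We check that $r'$ is a rank. Let $r'(u)=\nu$. The game on $u$ has finitely many positions, so (ii) gives $u\cup t\to_W\X_\nu$ for all sufficiently remote $t\sub W$. If $u\cup t\in\LL$, then $\nu>0$, and since this game too is finite, $r'(u\cup t)<\nu$. Now apply Lemma~\ref{lem:rank} to $\LL$ and $W$.
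\end{proof}

Let $\Sy\in V$. An ultrafilter $\U$ in a ccc extension of $V$ is \emph{$\Sy$-Ramsey over $V$} if its members are large and, for every $\Lambda$ with finite blocks and every $\X$, some member of $\U$ is either $\X$-free or $B$-winning for an unavoidable $B\in V$.

\begin{corollary}\label{cor:ramsey}
\begin{enumerate}
\item Every unavoidable $B$ is the first coordinate of a good pair.
\item In a ccc extension of $V$ satisfying $\CH$, every large set belongs to an ultrafilter that is $\Sy$-Ramsey over $V$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The finite sets including no member of $B$ carry a rank with values below some $\rho<\w_1$. If $F$ includes no free member of $B$, this restricts to a rank on the finite free subsets of $F$. So we may let $B'$ consist of the finite sets that include a member of $B$ and a member of $B_\rho$.

(2) Build a $\sub^*$-decreasing $\w_1$-sequence of large sets, treating each subset of $\w$ by Lemma~\ref{lem:basic}(1) and each pair $(\Lambda,\X)$ as follows. If the current set has a large free subset, pass to it. Otherwise Theorem~\ref{thm:ramsey} applies for some $\rho<\w_1$, with $B_\rho\in V$.
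\end{proof}

Fix a large regular $\theta$. By a \emph{model} we now mean the transitive collapse of a countable elementary submodel of $H(\theta)$. A function $g$ is \emph{unbounded over} $M$ if, for each $h\in\w^\w\cap M$, we have $h(k)\le g(k)$ infinitely often. A finite set $t$ is \emph{$g$-short} if $\max t\le g(\min t)$.

\begin{lemma}\label{lem:local}
Let $N$ be a model containing $\Sy$, and let $g$ be increasing and dominate $\w^\w\cap N$. There is a system $\Sy^g\supseteq\Sy$ such that:
\begin{enumerate}
\item every $\Sy^g$-large set includes infinitely many $g$-short members of each $\Sy$-unavoidable $B\in N$;
\item if $M$ is a generic extension of $N$ and $g$ is unbounded over $M$, then every $\Sy$-large set in $M$ is $\Sy^g$-large.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $B^g$ for the family of $g$-short members of $B$. Form $\Sy^g$ by adding to $\Sy$ the pairs $(B^g,(B')^g)$ for all $(B,B')$ that are good in $N$. By Corollary~\ref{cor:ramsey}(1), the new shapes are the $B^g$ with $B\in N$ unavoidable. This gives (1).

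For (2), let $F\in M$ be large and $B\in N$ unavoidable. Let $h(k)$ be least such that $F\cap[k,h(k)]$ includes a member of $B$. That member is $g$-short whenever $h(k)\le g(k)$.

Taking $F=\w$ shows that the new shapes are infinite, and (S1) follows. Nonempty subsets of short sets are short, which gives (S2).

For (S3), let $(B,B')$ be good in $N$; this covers the pairs in $\Sy$. Let $C\in N$ be unavoidable. Let $C^*$ consist of the finite $t$ that, for all $\Lambda$ and $\X$, include a free member of $B$ or a $B'$-winning member of $C$. Argue in $N$. If $F$ is large, then for each $(\Lambda,\X)$ some initial segment of $F$ satisfies this alternative. For a fixed finite set the alternative is a clopen condition on the compact space of pairs $(\Lambda,\X)$. So one initial segment works for all pairs, and $C^*$ is unavoidable.

An $\Sy^g$-large set therefore includes a short member of $C^*$, and hence a free member of $B^g$ or a $B'$-winning member of $C^g$. This proves (S3) for old and new pairs and shapes alike.
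\end{proof}

\section{The model}\label{sec:model}

Assume $\CH$ in $V$. We first describe the iterands, and then a $\sigma$-closed forcing that assembles them into an iteration of length $\w_2$.

Fix $\ell:\w\to\w$ taking each value infinitely often. The $i$th term of a sequence of moves has \emph{label} $\ell(i)$. Let $\Lambda$ be a partition with finite blocks. A \emph{promise} is a pair $(F,E)$, where $F\sub\w$ is infinite, $E=\langle E_n:n\in\w\rangle$ is a sequence of subsets of $\w$, and every block that meets $F$ meets every $E_n$. Promises are ordered by coordinatewise inclusion. A set move \emph{obeys} $(F,E)$ if it is included in $F$. A point move with label $n$ obeys $(F,E)$ if it lies in $E_n$.

For a downward directed family $\Q$ of promises, let $\MM(\Q)$ consist of the triples $(\sigma,F,E)$ with $\sigma$ a position and $(F,E)\in\Q$. A condition is extended by appending moves that obey $(F,E)$ and by shrinking the promise. This poset is $\sigma$-centered. It adds an infinite sequence $x$ of moves, from which the generic filter can be read off, and almost all moves of $x$ obey any given promise in $\Q$. Let $W(x)$ be the union of the set moves of $x$, and $D_n(x)$ the set of its point moves with label $n$. The $D_n(x)$ are infinite and disjoint. If all first coordinates in $\Q$ are large, then by density $W(x)$ is large.

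Let $\U$ be a free ultrafilter, let $f\in\w^\w$, and let $\Gamma(n,J)\in J$ for each $n$ and each block $J$. For $F\in\U$, define $E_n(F)\sub\Lambda[F]$ by putting, for each block $J$ meeting $F$,
\[
E_n(F)\cap J=\begin{cases}\{\Gamma(n,J)\}&\text{if }\min J\le f(n),\\ F\cap J&\text{if }\min J>f(n).\end{cases}
\]
Let $\Q(\U,f,\Gamma)$ consist of the promises that include $(F,E(F))$ for some $F\in\U$. Its first coordinates are the members of $\U$. Note that $W(x)$ and each $D_n(x)$ are almost contained in $F$ if almost all moves of $x$ obey $(F,E(F))$.

\begin{lemma}\label{lem:step}
Let $N$ be a model containing $\Sy$, and $M$ a ccc extension of $N$. In $M$, let $\U$ be $\Sy$-Ramsey over $N$ and let $\Q=\Q(\U,f,\Gamma)$. In any outer universe, let $\Q'\supseteq\Q$ be a directed family of promises with $\Sy$-large first coordinates. Then $\MM(\Q')$ forces that $x$ is $\MM(\Q)$-generic over $M$.

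If $g$ is as in Lemma~\ref{lem:local} and these first coordinates are $\Sy^g$-large, it also forces that $g$ is unbounded over $M[x]$.
\end{lemma}
\begin{proof}
The inclusion $\MM(\Q)\sub\MM(\Q')$ preserves incompatibility. So let $\mathcal D\in M$ be dense in $\MM(\Q)$ and let $(\sigma,F,E)\in\MM(\Q')$. We must find a member of $\mathcal D$ compatible with it.

For a position $\tau$ lying beyond the blocks of $\sigma$, compute labels in $\sigma\cat\tau$. Obtain $\tau^*$ by replacing each point move with label $n$ in a block $J$ by $\Gamma(n,J)$ whenever $\min J\le f(n)$. Let $\X\in M$ consist of those $\tau$ for which $\sigma\cat\tau^*$ is the stem of a member of $\mathcal D$.

No $H\in\U$ is $\X$-free. To see this, extend $(\sigma,H,E(H))$ into $\mathcal D$, and replace each new move that was prescribed by $\Gamma$ with a point of $H$ in the same block. Hence some $W\in\U$ is $B$-winning for an unavoidable $B\in N$.

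We may assume $(F,E)\sub(W,E(W))$. Choose $u\in B$ with $u\sub F$, beyond the blocks of $\sigma$, and let I follow his strategy for $u\to_W\X$. Suppose II is asked for a point with label $n$ in a block $J$. As $J$ meets $F$, the set $E_n\cap J$ is nonempty. If $\min J>f(n)$, this set lies in $W$, and II plays one of its points. Otherwise it equals $\{\Gamma(n,J)\}$, and II plays any point of $W\cap J$. The play reaches some $\tau\in\X$, and all moves of $\tau^*$ obey $(F,E)$. This gives the required member of $\mathcal D$.

For the second assertion, let $\dot h\in M$ name an increasing function. This time let $\X$ consist of the nonempty $\tau$ such that some condition of $\MM(\Q)$ with stem $\sigma\cat\tau^*$ forces $\dot h(\max J)\le\min J'$, where $J$ and $J'$ are the first and last blocks of $\tau$. No member of $\U$ is free: make one move, decide the value, and make another move far out. Repeat the argument with a $g$-short $u\in B$, with $k=\min u$ as large as desired. The resulting extension forces
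\[
\dot h(k)\le\dot h(\max J)\le\min J'\le\max u\le g(k).\qedhere
\]
\end{proof}

An \emph{$\Sy$-iteration} is a finite support iteration of countable length whose $i$th iterand is $\MM(\Q(\dot\U_i,\dot f_i,\dot\Gamma_i))$, for a ground model partition $\Lambda_i$. Here $\dot\U_i$ is forced to be $\Sy$-Ramsey over the ground model and to contain $W(x_j)$ for all $j<i$. It follows that the $\U_i$ increase and the $W(x_i)$ decrease modulo finite sets.

\begin{definition}
An \emph{approximation} is a tuple $\bp=(N,\Sy,\PP,a)$, where $N$ is a model in which $\Sy$ is a system and $\PP$ is an $\Sy$-iteration, and $a\sub\w_2$ has order type equal to the length of $\PP$. We index the coordinates of $\PP$ by $a$.

A sequence $\bar x$ is \emph{$\bp$-generic} if $\bar x\rest a$ is $\PP$-generic over $N$. We then write $N^\bp[\bar x]$ for the extension and $N^\bp[\bar x\rest\alpha]$ for its part below $\alpha$. For $\alpha\in a$, let $\U^\bp_\alpha$ and $\Q^\bp_\alpha$ be the resulting ultrafilter and family of promises.

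Let $\AP$ be the set of approximations, with $\bq\le\bp$ if:
\begin{itemize}
\item[$\circ$] $N^\bp\sub N^\bq$, $\Sy^\bp\sub\Sy^\bq$ and $a^\bp\sub a^\bq$;
\item[$\circ$] the induced map between the order types lies in $N^\bq$, and the partitions agree on $a^\bp$;
\item[$\circ$] every $\bq$-generic sequence is $\bp$-generic and gives $\Q^\bp_\alpha\sub\Q^\bq_\alpha$ for all $\alpha\in a^\bp$.
\end{itemize}
\end{definition}

The last clause is $\Pi^1_1$, so it applies to sequences in forcing extensions. It also applies to generic initial segments, since these can be completed. The generic filter is recovered from $\bar x$ by an absolute recursion, so $\bq\le\bp$ implies $N^\bp[\bar x\rest\alpha]\sub N^\bq[\bar x\rest\alpha]$.

Let $\PP^*$ be a finite support iteration of posets $\MM(\Q^*_\alpha)$, possibly in an outer universe, indexed by a superset of $a^\bp$. Say that $\PP^*$ \emph{follows} $\bp$ if at each $\alpha\in a^\bp$ it uses the partition of $\bp$ and forces the following: if $\bar x\rest\alpha$ is generic for the part of $\bp$ below $\alpha$, then $\Q^*_\alpha$ includes $\Q^\bp_\alpha$ and has $\Sy^\bp$-large first coordinates.

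\begin{lemma}\label{lem:follow}
If $\PP^*$ follows $\bp=(N,\Sy,\PP,a)$, it forces that $\bar x$ is $\bp$-generic. If $g$ is as in Lemma~\ref{lem:local} and the first coordinates are $\Sy^g$-large, it forces that $g$ is unbounded over $N^\bp[\bar x]$. The same holds for initial segments.
\end{lemma}
\begin{proof}
Induct on the initial segments of $a$. The successor step is Lemma~\ref{lem:step}. For the limit step, suppose $a$ has no maximum; we may assume that $\PP^*$ ends at $\sup a$. Any $p^*\in\PP^*$ has support below some $\alpha\in a$.

Let $\mathcal D\in N$ be dense in $\PP$. By the induction hypothesis, we can extend $p^*$ below $\alpha$ so that, for some $p\in\mathcal D$, it forces $p\rest\alpha$ into the generic filter over $N$. The finitely many remaining coordinates of $p$ name conditions in the corresponding iterands of $\PP^*$. Appending them forces $p$ into that filter.

Now let $\dot h\in N$ name a function. In $N^\bp[\bar x\rest\alpha]$, choose $h$ and conditions $p_k$ such that $p_k\rest\alpha$ is in the generic filter and $p_k\Vdash\dot h(k)=h(k)$. By the induction hypothesis $h(k)\le g(k)$ for arbitrarily large $k$. Decide such a $k$ and $p_k$, and append as before.
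\end{proof}

Approximations $\bp_k=(N,\Sy,\PP,a_k)$, $k<2$, are \emph{twins} if $a_0\cap a_1$ is an initial segment of both $a_0$ and $a_1$, and $a_0$ lies below $a_1\setminus a_0$. We allow $a_0=a_1$.

\begin{lemma}\label{lem:amalgam}
\begin{enumerate}
\item Every decreasing sequence $\langle\bp_k:k\in\w\rangle$ in $\AP$ has a lower bound $\bq$. We may add countably many new coordinates with prescribed partitions, and put any given hereditarily countable set into $N^\bq$.
\item Twins $\bp_0,\bp_1$ have a lower bound $\bq$ such that some $g\in V$ is unbounded over $N^{\bp_1}[\bar x]$ for every $\bq$-generic $\bar x$.
\item In \textup{(2)}, suppose $a_0\ne a_1$. Let $\beta'=\min(a_0\setminus a_1)$ and $\beta=\min(a_1\setminus a_0)$, and let $\dot X\in N$ be a $\PP$-name for a subset of $\w$. We can choose $\bq$ so that the following holds for every $\bq$-generic $\bar x$, where $X$ is the value of $\dot X$ in $N^{\bp_0}[\bar x]$. If
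\begin{equation}\tag{$\dagger$}
X\sub^*W(x_{\beta'})\quad\text{and}\quad W(x_\gamma)\sub^*\Lambda_\beta[X]\text{ for some }\gamma\in a_0,
\end{equation}
then $X$ has infinite intersection with every $S\in N^{\bp_1}[\bar x]$ that is wide for the sets $D_n(x_\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $a_k$ for $a^{\bp_k}$. In (1), let $\Sy^*$ be the union of the systems, and let $a^*$ consist of $\bigcup_ka_k$ and the new coordinates. In (2) and (3), take an increasing $g$ dominating $N$, and let $\Sy^*=\Sy^g$ and $a^*=a_0\cup a_1$.

We construct in $V$ an $\Sy^*$-iteration $\PP^*$, indexed by $a^*$, that follows every $\bp_k$. We then obtain $\bq$ by collapsing a countable elementary submodel containing all these objects. By elementarity and Lemma~\ref{lem:follow}, $\bq$ will satisfy (1) or (2).

\smallskip
\emph{The ultrafilters.} Work after the stages below $\alpha\in a^*$. Let $\U^k(\alpha)$ be the ultrafilter of $\bp_k$ at $\min(a_k\setminus\alpha)$, or $\{\w\}$ if $a_k\sub\alpha$. This countable family is determined by $\bar x\rest\alpha$. We check that the $\U^k(\alpha)$ form a chain and consist of $\Sy^*$-large sets.

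In (1), a member of $\U^k(\alpha)$ lies in $N^{\bp_{k+1}}[\bar x\rest\alpha]$ and belongs to an ultrafilter of $\bp_{k+1}$ extending $\U^{k+1}(\alpha)$. So it belongs to $\U^{k+1}(\alpha)$, and it is large for all the systems. For twins, the two families agree if $\alpha\in a_0\cap a_1$. If $\alpha\in a_0\setminus a_1$, then $\U^1(\alpha)=\U^0(\min(a_0\setminus a_1))\sub\U^0(\alpha)$. Otherwise $\U^0(\alpha)=\{\w\}$. Largeness follows from Lemmas~\ref{lem:follow} and~\ref{lem:local}(2).

We want $\U^*_\alpha$ to include all the $\U^k(\alpha)$ and to contain $W(x_\gamma)$ for all $\gamma\in a^*\cap\alpha$. By Corollary~\ref{cor:ramsey}(2), it suffices that $F\cap W(x_\gamma)$ be $\Sy^*$-large for every $F\in\U^k(\alpha)$. If some $\gamma'\in a_k$ lies in $[\gamma,\alpha)$, this set almost contains $F\cap W(x_{\gamma'})\in\U^k(\alpha)$. If not, then $F\in\U^k(\gamma)\sub\U^*_\gamma$, so $F$ almost contains the $\Sy^*$-large set $W(x_\gamma)$.

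\smallskip
\emph{The promises.} For twins we may keep the functions $f$ and $\Gamma$ given at $\alpha$. At a new coordinate any choice will do.

In the remaining case of (1), the union of the $\Q^{\bp_k}_\alpha$ is countable and directed. Take a coinitial decreasing sequence $(F^j,E^j)$ in it, with functions $f_j$ such that $E^j_n\cap J=F^j\cap J$ whenever $\min J>f_j(n)$. Let $f^*$ dominate every $f_j$. Choose $\Gamma^*(n,J)\in E^j_n\cap J$, where $j\le\min J$ is largest such that $J$ meets $F^j$; if there is no such $j$, choose it arbitrarily. For each $j$ and all large $m$, the promise $(F^j\setminus m,E(F^j\setminus m))$ computed from $f^*$ and $\Gamma^*$ is included in $(F^j,E^j)$. So $\Q(\U^*_\alpha,f^*,\Gamma^*)$ includes each $\Q^{\bp_k}_\alpha$.

\smallskip
\emph{The modification for \textup{(3)}.} At stage $\beta$ the set $X$ is already known. If $(\dagger)$ holds, replace the functions $f,\Gamma$ of $\bp_1$ by $f^*=\max(f,g)$ and
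\[
\Gamma^*(n,J)=\begin{cases}\min(X\cap J)&\text{if }\min J>f(n)\text{ and }X\cap J\ne\emptyset,\\ \Gamma(n,J)&\text{otherwise.}\end{cases}
\]
By $(\dagger)$, the set $H=\Lambda_\beta[X]$ belongs to $\U^*_\beta$, and $X\sub^*F$ for every $F\in\U^1(\beta)=\U^0(\beta')$. So for large $m$, the new promise attached to $(F\cap H)\setminus m$ is included in the old promise attached to $F$. Thus $\PP^*$ still follows $\bp_1$.

Let $S\in N^{\bp_1}[\bar x]$ be wide. In that model choose, for each $k$, some $n\ge k$ and a point $h(k)\in S\cap D_n(x_\beta)$ whose block $J$ satisfies $\min J>\max(f(n),k)$. For infinitely many $k$ we have $h(k)\le g(k)$, and then $f(n)<\min J\le f^*(n)$. Almost all moves of $x_\beta$ obey the new promise attached to $H$. So for almost all such $k$ we have $h(k)=\Gamma^*(n,J)\in X$. Hence $S\cap X$ is infinite. As this is forced by $\PP^*$, it passes to $\bq$ by elementarity.
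\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:amalgam}(1), $\AP$ is $\sigma$-closed. By $\CH$ and the $\Delta$-system lemma, any $\aleph_2$ approximations include two distinct twins. So $\AP$ has the $\aleph_2$-cc. Let $\bG\sub\AP$ be generic and put $V_0=V[\bG]$. This model has the same reals as $V$ and satisfies $\CH$. Every $\alpha<\w_2$ is a coordinate of some member of $\bG$, and so receives a partition $\Lambda_\alpha$.

In $V_0$ define a finite support iteration $\PP^*$ of length $\w_2$, using at stage $\alpha$ the poset $\MM(\Q^*_\alpha)$, where
\[
\Q^*_\alpha=\bigcup\{\Q^\bp_\alpha:\bp\in\bG,\ \alpha\in a^\bp\}.
\]
By induction and Lemma~\ref{lem:follow}, each $\Q^\bp_\alpha$ is defined. Since $\bG$ is a filter, $\Q^*_\alpha$ is directed and $\PP^*$ follows every $\bp\in\bG$. We are in the setting of Section~\ref{sec:criterion}.

For $\bp\in\bG$, each condition $p$ of the iteration of $\bp$ can be read as a condition $p^\bp$ of $\PP^*$. It can be rewritten in the same form using any $\bq\le\bp$ in $\bG$. Conditions of this form are dense in every initial segment of $\PP^*$. This follows by induction on the top coordinate: decide which approximation, and which of its names, supply that coordinate.

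Any name for a real in $V_\alpha$ can thus be taken to use countably many such conditions. As $\bG$ is countably directed, they can all be written using one $\bp\in\bG$. The name is then coded by a hereditarily countable set in $V$, which by density belongs to $N^\bq$ for some $\bq\le\bp$ in $\bG$. Therefore
\begin{equation}\tag{$\ddagger$}
\text{every real of }V_\alpha\text{ lies in }N^\bq[\bar x\rest\alpha]\text{ for some }\bq\in\bG.
\end{equation}

Let $W_\alpha=W(x_\alpha)$. By $(\ddagger)$, the union of the $\U^\bp_\alpha$ over $\bp\in\bG$ is an ultrafilter of $V_\alpha$. These ultrafilters increase with $\alpha$. Their union $\V$ contains every $W_\alpha$ and satisfies (H1). Property (H2) follows by density from $(\ddagger)$ and Lemma~\ref{lem:amalgam}(2) with $\bp_0=\bp_1$.

To prepare for (H3), we show that for every infinite $X\in V_{\w_2}$ there is a partition $\Lambda\in V$ with $\Lambda[X]\in\V$. Let $h(k)=\min(X\setminus k)$. Some increasing $f\in V$ satisfies $\{k:h(k)\le f(k)\}\in\V$. Otherwise, by (H1), $h$ would dominate all such $f$ on a single $W_\delta$, contrary to (H2). In $V$ choose $0=m_0<m_1<\cdots$ with $m_{j+1}>f(m_j)$. The ultrafilter $\V$ contains the union of the intervals $[m_j,m_{j+1})$ of one parity. Merging each of these with its successor gives $\Lambda$.

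Now let the $X_\alpha$ be as in (H3), and let $C\sub\w_2$ be a club. One $\Lambda\in V$ satisfies $\Lambda[X_\alpha]\in\V$ for unboundedly many $\alpha$. Return to $V$, and let $r\in\AP*\dot\PP^*$ be any condition forcing these statements. It suffices to find an extension of $r$ forcing that some $\beta\in\dot C$ is as required.

Take $\mathcal M\prec H(\chi)$, for a large $\chi$, of size $\aleph_1$ and closed under countable sequences, containing the forcing, $r$ and the names. Let $\beta=\mathcal M\cap\w_2$. By the $\aleph_2$-cc, $r$ forces $\beta\in\dot C$. The coordinates of the approximation in $r$ lie below $\beta$, so we may extend $r$ to make $\Lambda_\beta=\Lambda$. We claim that this extension forces the sets $D_n(x_\beta)$ to work. They are almost contained in each $W_\alpha$, $\alpha<\beta$.

Suppose a further extension forces that $\dot S$ is wide and almost disjoint from all $\dot X_\alpha$, $\alpha<\beta$. By $(\ddagger)$, we may take it to be $(\bp_1,p^{\bp_1})$, where $\bp_1=(N,\Sy,\PP,a_1)$, and assume that it forces $\dot S\in N^{\bp_1}[\bar x]$. We may also assume that, for some $\alpha>\beta$, some $\gamma\in a_1$ and some name $\dot X\in N$, it forces:
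\[
\dot X_\alpha\text{ is the value of }\dot X\text{ in }N^{\bp_1}[\bar x],\qquad \dot X_\alpha\sub^*W_\beta,\qquad W_\gamma\sub^*\Lambda[\dot X_\alpha].
\]
The objects $N,\Sy,\PP,p,\dot X,\Lambda$ and $a_1\cap\beta$ all belong to $\mathcal M$. By elementarity there is $\bp_0=(N,\Sy,\PP,a_0)\in\mathcal M$, with $a_1\cap\beta$ an initial segment of $a_0$, such that $(\bp_0,p^{\bp_0})$ forces the corresponding three statements. In them $\alpha$ is replaced by some $\alpha'<\beta$, the ordinal $\gamma$ by a member of $a_0$, and $\beta$ by the first element $\beta'$ of $a_0$ after $a_1\cap\beta$.

As $a_0\sub\beta$, the approximations $\bp_0$ and $\bp_1$ are twins. Take $\bq$ from Lemma~\ref{lem:amalgam}(3). The conditions $p^{\bp_0}$ and $p^{\bp_1}$ agree on $a_0\cap a_1$ and have disjoint supports elsewhere, so $\bq$ forces them to be compatible. A common extension forces $(\dagger)$ for $X=X_{\alpha'}$. It therefore forces $\dot S\cap\dot X_{\alpha'}$ to be infinite, a contradiction.

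This proves (H3). By Theorem~\ref{thm:criterion} there is no Efimov space in $V_{\w_2}$. Finally, (H1) gives $\spl=\cc=\aleph_2$, and (H2) gives $\bb=\aleph_1$.
\end{proof}

\section{The consistency of $\sr<\zz$}\label{sec:z}

We use maps from Stone spaces of measure algebras, which were brought to bear on convergent sequences in \cite{DF,BNS}. Measures are Radon probability measures, and $\{0,1\}^\kappa$ carries the product measure. Let $\sigma_i$ be the map that flips its $i$th coordinate.

\begin{lemma}\label{lem:z}
Let $\kappa$ be regular and uncountable. Suppose that $\bb\ge\kappa$, that $\{0,1\}^\kappa$ is not covered by $\kappa$ Baire null sets, and that for any $\kappa$ countable subsets of $\kappa$, some infinite subset of $\kappa$ is almost disjoint from them all. Then $\zz>\kappa$.
\end{lemma}
\begin{proof}
Suppose $K\sub[0,1]^\kappa$ is infinite and compact, with no non-trivial convergent sequence. Then $K$ is not scattered. Passing to a closed subspace and changing the embedding, we may assume that coordinate $0$ maps $K$ onto the Cantor set, which we identify with $\{0,1\}^\w$.

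First we show that $K$ carries no measure of Maharam type $\kappa$. Otherwise, by Maharam's theorem, it carries one whose measure algebra is that of $\{0,1\}^\kappa$. Let $Z$ be the Stone space of this algebra and $\phi:Z\to K$ the canonical continuous map. Each $\sigma_i$ acts on $Z$. The closed set $\{z:\phi(\sigma_iz)=\phi(z)\}$ is nowhere dense. Indeed, otherwise all continuous functions on $K$ would be $\sigma_i$-invariant on one set of positive measure, and by density in $L^1$ so would the $i$th coordinate function of $\{0,1\}^\kappa$.

Each coordinate of $\phi$ is invariant under all $\sigma_i$ with $i$ outside some countable set. Choose an infinite set $\{i_n:n\in\w\}$ almost disjoint from these $\kappa$ sets. By the Baire category theorem, choose $z$ with $\phi(\sigma_{i_n}z)\ne\phi(z)$ for all $n$. Then $\phi(\sigma_{i_n}z)\to\phi(z)$, a contradiction.

For $J\sub\kappa$, let $\pi_J:K\to K_J$ be the projection onto its image. We next find $J\ni0$ with $|J|<\kappa$, and a measure $\mu$ on $K_J$ that has the standard marginal at $0$ and only one lifting to $K$. Start with $J=\{0\}$. If the current measure has two liftings, add finitely many coordinates that distinguish them and continue with the marginal of their average. This strictly enlarges $L^2$: the density of either lifting on the new coordinates is nonconstant, but its conditional expectation on the old ones is $1$. Take inverse limits at limit steps. By the previous two paragraphs, the process stops before $\kappa$ steps.

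By uniqueness and the Hahn--Banach theorem, each coordinate function on $K$ lies between $h_0\circ\pi_J$ and $h_1\circ\pi_J$, for continuous $h_0,h_1$ with $\int(h_1-h_0)\,d\mu$ arbitrarily small. Let $T$ be the set of points of $K_J$ with exactly one preimage. It follows that $[0,1]^J\setminus T$ is covered by $\kappa$ Baire $\mu$-null sets.

We use the relative form of Maharam's theorem \cite[\S\S331--333]{Fremlin}: if a probability algebra has type less than $\kappa$, every measure-preserving embedding of a closed subalgebra into the algebra of $\{0,1\}^\kappa$ extends to the whole algebra. This gives Baire functions $\xi_\alpha$ on $\{0,1\}^\kappa$, $\alpha\in J$, with joint distribution $\mu$ and with $\xi_0(z)=z\rest\w$.

For each $\alpha\in J$ we have $\|\xi_\alpha\circ\sigma_n-\xi_\alpha\|_1\to0$ as $n\to\infty$ in $\w$. Since $|J|<\bb$, one increasing sequence $\langle n_k\rangle$ makes all these norms summable. Hence $\xi_\alpha\circ\sigma_{n_k}\to\xi_\alpha$ almost everywhere, for each $\alpha$. Write $\xi=\langle\xi_\alpha:\alpha\in J\rangle$. Avoiding $\kappa$ null sets, choose $z$ such that $\xi(z)$ and all $\xi(\sigma_{n_k}z)$ lie in $T$ and $\xi(\sigma_{n_k}z)\to\xi(z)$. These points differ at coordinate $0$. By compactness their preimages form a non-trivial convergent sequence in $K$.
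\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:z}]
Let $\kappa=\aleph_{\w+1}$. In the ground model $\aleph_\w^{\aleph_0}=\kappa^+$. So the branches of the tree $\aleph_\w^{<\w}$ give an almost disjoint family of $\kappa^+$ countably infinite subsets of $\kappa$. A countable set has infinite intersection with at most $2^{\aleph_0}<\kappa$ of them. In a ccc extension, countable sets of ordinals are covered by countable ground model sets. So the last hypothesis of Lemma~\ref{lem:z} holds in every such extension.

Iterate Hechler forcing for $\kappa$ steps with finite support, and then force with the measure algebra of $\{0,1\}^{\kappa^+}$. The Hechler reals remain a scale, so $\bb=\kappa$, and the random reals give $\mathbf{non}(\mathcal N)=\aleph_1$. Any $\kappa$ Baire null subsets of $\{0,1\}^\kappa$ are coded using $\kappa$ of the random coordinates, and a fresh block of $\kappa$ coordinates gives a point outside them all. Thus $\zz>\kappa$. On the other hand, Brian and Dow proved that $\bb\le\sr\le\max\{\bb,\mathbf{non}(\mathcal N)\}$ \cite[Sections 3 and 4]{BD}. So $\sr=\kappa$.
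\end{proof}

\section{Open questions}\label{sec:questions}

Our approximations are countable, and this ties the construction to $\cc=\aleph_2$.

\begin{question}
Is the absence of Efimov spaces consistent with $\cc>\aleph_2$?
\end{question}

Theorem~\ref{thm:z} concerns weight, and leaves open whether the cofinality hypothesis is needed in Dow's existence theorem.

\begin{question}
Does $\spl<\cc$ alone imply that there is an Efimov space?
\end{question}

\end{document}
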